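\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newcommand{\R}{\mathbb{R}}\newcommand{\TT}{\mathbb{T}}\newcommand{\region}{\mathbb{G}}
\newcommand{\bw}{\mathbf{w}}\newcommand{\bz}{\mathbf{z}}\newcommand{\be}{\mathbf{e}}
\newcommand{\bj}{\mathbf{j}}\newcommand{\bd}{\mathbf{d}}\newcommand{\bq}{\mathbf{q}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\bJ}{\mathbf{J}}\newcommand{\bK}{\mathbf{K}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cI}{\mathcal{I}}
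\newcommand{\cO}{\mathcal{O}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}\newcommand{\fe}{\mathfrak{e}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The Riemann Problem and Wave Breaking for Kink Trains]{The Riemann Problem and Wave Breaking for Kink Trains of the Nonlinear Klein-Gordon Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large-amplitude kink trains of $u_{tt}-u_{xx}+V'(u)=0$, for an arbitrary smooth periodic potential $V$, in the two situations where Whitham's modulation equations are singular. For the Riemann problem between two dense kink trains in expansion, we prove that every solution, with an arbitrarily large perturbation of finite energy, follows Whitham's rarefaction wave as $t\to\infty$. If the trains are not in expansion, no self-similar modulated kink train describes the solution, even with shocks allowed. For a prepared slow modulation that steepens to a generic gradient catastrophe, we follow the exact solution through the catastrophe. We prove that it is described there by a pole-free solution of the second member of the Painlev\'e-I hierarchy, which is the same for all potentials. Integrability of the wave equation is not assumed.
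\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $u=u(x,t)$ be a real solution of the nonlinear Klein-Gordon equation
\begin{equation}\label{KG}
u_{tt}-u_{xx}+V'(u)=0,
\end{equation}
in which $V$ is smooth and periodic. The best known example is the sine-Gordon equation, but in general \eqref{KG} is not integrable.

The periodic traveling waves of \eqref{KG} fall into four families. Jones, Marangell, Miller and Plaza \cite{JMMP} proved that the subluminal rotational waves, which we call \emph{kink trains}, are spectrally stable. They showed that the other waves are unstable, apart from possible exceptions of superluminal librational type. They also related the spectrum near the origin to the type of Whitham's modulation equations \cite{Wh}, which are hyperbolic for kink trains. They did not treat the nonlinear dynamics.

Hyperbolicity makes the modulation equations locally well posed, but it does not keep their solutions smooth. Since the work of Gurevich and Pitaevskii \cite{GP}, the applications of modulation theory have therefore centered on two singular problems. The first is the \emph{Riemann problem}: two different wavetrains are placed side by side, and one asks what is seen as $t\to\infty$. Whitham \cite{Wh} already asked whether the parameters of a wavetrain can jump across a shock. The second is \emph{wave breaking}: a smooth modulation steepens until its gradient is infinite, and one asks what the exact solution does at that moment. Dubrovin \cite{Du} conjectured a universal answer for Hamiltonian perturbations of hyperbolic equations; see \cite{DGKM} for systems. The answer is a special solution of the Korteweg-de Vries (KdV) equation, introduced in \cite{GP}, which also solves a fourth-order Painlev\'e equation \cite{Su}.

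Smooth modulations have been justified on bounded intervals of slow time for plane waves of the nonlinear Schr\"odinger equation \cite{DS,BKZ}, and for analytic oscillations of wave equations with power nonlinearity \cite{Le}. Nonlinear stability of a single KdV wavetrain under localized perturbations was obtained recently in \cite{BdR}. The rigorous work on the two singular problems that is closest to ours uses integrability. Claeys and Grava \cite{CG} proved Dubrovin's conjecture for KdV; see \cite{GGM} for the Benjamin-Ono equation. Buckingham and Miller \cite{BM} and Lu and Miller \cite{LM} analyzed superluminal sine-Gordon waves, including their elliptic catastrophe. For non-integrable equations there is a formal and numerical theory \cite{El,SH,Ka}, and there are theorems for the viscous analogue of breaking \cite{Il,ChG,ACG}.

Our aim is to treat both singular problems for kink trains, with a general potential. In each problem the object that becomes singular is the set of parameters of a rapid oscillation of large amplitude. The oscillation supports infinitely many bands of linear waves, which the modulation equations ignore and which the singularity could amplify.

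For the Riemann problem we complete the square as in \cite{Bo} and use the result as a relative energy, in the spirit of \cite{Da,DiP}. In a centered wave the growth rate of this energy is a multiple of $1/t$, and everything depends on the constant. We compute the constant in Lorentz-invariant form and bring it below the critical value by a bilinear estimate. For wave breaking we take $u$ itself as the independent variable. Equation \eqref{KG} then becomes exactly a symmetric hyperbolic system with periodic coefficients, whose average is Whitham's system.

The plan is as follows. Section \ref{sec:structure} describes the modulation equations and the relative energy. The Riemann problem is treated in \S\ref{sec:riemann}, where the main results are Theorems \ref{th:rare} and \ref{th:noshock}. The hyperbolic system is derived in \S\ref{sec:hod}, and the Painlev\'e solution is constructed in \S\ref{sec:painleve}. Wave breaking is the subject of \S\ref{sec:break}, where the main result is Theorem \ref{th:break}. We collect the conclusions in \S\ref{sec:summary} and say what remains open in \S\ref{sec:ext}.

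\subsection*{On notation}
Vectors and matrices are set in lower and upper case boldface. For a function $f$ on $\TT=\R/2\pi\mathbb{Z}$ we write $\av f=\bar f$ for its mean, $\tilde f=f-\bar f$, and $\cI f$ for the primitive of $\tilde f$ with mean zero. A prime on a function of $(u,E)$ denotes $\partial_u$. An unlabeled norm is the $L^2$ norm at fixed time.

\section{Structure of modulated kink trains}\label{sec:structure}
\subsection{Basic assumptions on $V$}
\begin{assumption}\label{as:V}
The potential $V$ is of class $C^\infty$, $2\pi$-periodic and not constant.
\end{assumption}
Let $\region=\{(c,E):|c|<1,\ E<\min V\}$, and put
\[
c=\tanh\chi,\quad\gamma=\cosh\chi,\quad g(u,E)=\sqrt{2(V(u)-E)},\quad M_j(E)=\av{g^j}.
\]
The kink train with parameters $(c,E)\in\region$ is $u=f(x-ct)$, where $f_z=\gamma g(f,E)$. Its mean slope is $\gamma/M_{-1}$, so the kinks are dense when $E$ is very negative. We have $M_j'=-jM_{j-2}$, and $j\mapsto\log M_j$ is strictly convex. Hence
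\begin{equation}\label{Delta}
\Delta:=M_1M_{-3}-M_{-1}^2=(M_1M_{-1})'>0,\qquad \Delta'=3(M_1M_{-5}-M_{-1}M_{-3})>0 .
\end{equation}

\subsection{Whitham's modulation equations}
Given a field $(c,E)(x,t)$, define the vectors $\be_0=(\cosh\chi,\sinh\chi)$ and $\be_1=(\sinh\chi,\cosh\chi)$ in $(t,x)$ components. Let $D_0,D_1$ be the derivatives along them, and set $p=D_0\chi$ and $q=D_1\chi$. Then
\[
\dv\be_0=q,\qquad\dv\be_1=p,\qquad[D_0,D_1]=pD_0-qD_1 .
\]
Averaging the conservation laws for the number of kinks, the energy and the momentum over a kink train gives
\begin{equation}\label{cons}
\dv\frac{\be_0}{M_{-1}}=0,\qquad
\dv\Big(\frac{M_1}{M_{-1}}\be_0\otimes\be_0+E\,\mathrm{diag}(1,-1)\Big)=0 .
\end{equation}
For Lipschitz fields these three equations are equivalent to the two equations
\begin{equation}\label{W}
M_1p=M_{-1}D_1E,\qquad M_{-1}q=M_{-3}D_0E .
\end{equation}
This is Whitham's system, in its known guise as relativistic gas dynamics (see \cite{Ka}). Define the sound speed $c_s$, a function $\Phi(E)$, and the Riemann invariants by
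\[
c_s=\tanh\eta_s=\frac{M_{-1}}{\sqrt{M_1M_{-3}}},\qquad\Phi'=-\sqrt{\frac{M_{-3}}{M_1}},\qquad r=\chi+\Phi,\quad s=\chi-\Phi .
\]
The pair $(r,s)$ maps $\region$ diffeomorphically onto a convex set, and \eqref{W} becomes
\begin{equation}\label{RI}
(D_0+c_sD_1)r=0,\qquad(D_0-c_sD_1)s=0 .
\end{equation}
The characteristic velocities are $\tanh(\chi\pm\eta_s)$. Differentiating $\sinh\eta_s=M_{-1}\Delta^{-1/2}$ gives
\begin{equation}\label{Lambda}
\Lambda:=1+\frac{d\eta_s}{d\Phi}=\frac{M_{-1}\Delta'}{2M_{-3}\Delta}>0 .
\end{equation}
Thus the system is genuinely nonlinear for every $V$.

For dense trains put $\delta=(\bar V-E)^{-1}$ and $\sigma^2=\av{\tilde V^2}$. Then $g^2=(2/\delta)(1+\delta\tilde V)$, and $\av{(1+\delta\tilde V)^a}=1+\frac12a(a-1)\delta^2\sigma^2+O(\delta^3)$. It follows that
\begin{equation}\label{dense}
1-c_s^2=\delta^2\sigma^2(1+O(\delta)),\qquad\Lambda=3+O(\delta)\qquad(E\to-\infty).
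\end{equation}

\subsection{A relative energy}
We measure the distance from a solution $u$ to the modulated train with parameters $(c,E)(x,t)$ by
\begin{equation}\label{vdef}
v_0=D_0u,\quad v_1=D_1u-g(u,E),\quad v_\pm=v_0\pm v_1,\quad H(t)=\int_\R|v|^2dx,
\end{equation}
where $|v|^2=v_0^2+v_1^2$. For constant parameters, $v=0$ exactly when $u$ is a translate of the corresponding kink train.

\begin{lemma}\label{lem:id}
Let $u$ solve \eqref{KG}, and let the field $(c,E)$ be Lipschitz. Then
\begin{equation}\label{veq}
\begin{split}
D_0v_0-D_1v_1&=g'v_1-qv_0+p(g+v_1)-g^{-1}D_1E,\\
D_0v_1-D_1v_0&=-g'v_0+pv_0-q(g+v_1)+g^{-1}D_0E .
\end{split}
\end{equation}
The current $\bj=\frac12|v|^2\be_0-v_0v_1\be_1$ satisfies
\begin{equation}\label{divj}
\dv\bj=-\tfrac12q|v|^2+pv_0v_1+(pg-g^{-1}D_1E)v_0-(qg-g^{-1}D_0E)v_1 .
\end{equation}
\end{lemma}
\begin{proof}
The wave operator is $D_0^2-D_1^2+qD_0-pD_1$. Also $gg'=V'$ and $g_E=-1/g$. These facts give the first equation in \eqref{veq}, and the formula for $[D_0,D_1]$ gives the second. Multiply the equations by $v_0$ and $v_1$ respectively, and add. The terms containing $g'$ cancel, and \eqref{divj} follows.
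\end{proof}

Since $V'$ is globally Lipschitz, \eqref{KG} is globally well posed in $H^1_{\rm loc}\times L^2_{\rm loc}$. The identities and inequalities of \S\ref{sec:riemann} are derived for smooth solutions, and they extend to this space by density.

\section{The Riemann problem}\label{sec:riemann}
\subsection{Expansive data}
\begin{definition}[Riemann data]
A solution $u$ \emph{connects} $(c_-,E_-)\in\region$ to $(c_+,E_+)\in\region$ if the following holds at $t=0$. The pair $(u,u_t)$ lies in $H^1_{\rm loc}\times L^2_{\rm loc}$, and $v$, computed with the constants $(c_\pm,E_\pm)$, lies in $L^2(\R_\pm)$. The two states are \emph{expansive} if $r_-\le r_+$ and $s_-\le s_+$, and if $(r_-,s_+)$ are the Riemann invariants of a point $(c_m,E_m)\in\region$.
\end{definition}
The data need not be small perturbations, and they need not be monotone or slowly varying.

Inside the light cone write $(t,x)=\tau(\cosh\eta,\sinh\eta)$. By \eqref{Lambda}, expansive states are joined by a Lipschitz solution of \eqref{W} that depends only on $x/t$. This is the \emph{rarefaction wave}. It is constant outside two fans, either of which may be empty. In the left fan $r=r_-$ and $\eta=\chi-\eta_s$. In the right fan $s=s_+$ and $\eta=\chi+\eta_s$. In both fans $d\eta/d\chi=\Lambda$ and $E\le E_m$.

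By \eqref{cons} there is a phase $\theta(x,t)$, homogeneous of degree one, with $D_0\theta=0$ and $D_1\theta=1/M_{-1}$. We also need two periodic functions of $u$:
\begin{equation}\label{Pb}
P=\cI\Big(g-\frac{M_1}{M_{-1}}g^{-1}\Big),\qquad b=g\,\cI\Big(g^{-1}-\frac{M_{-1}}{M_{-3}}g^{-3}\Big).
\end{equation}
In both cases the argument of $\cI$ has mean zero.

\begin{theorem}[global validity of the rarefaction wave]\label{th:rare}
There is a number $E_0=E_0(V)$ with the following property. Let $u$ connect two expansive states, and suppose that either
\begin{itemize}
\item[(a)] $E_m\le E_0$, or
\item[(b)] $2\cosh\eta_s\max_u|b'|<1+\Lambda$ at every value of $E$ taken in the closed fans.
\end{itemize}
Compute $H$ with the rarefaction wave. Then there is $\kappa<1$ such that, for $t\ge1$,
\begin{equation}\label{rare}
H(t)\le Ct^\kappa,\qquad\sup_{|x|\le 2t}|u(x,t)-\theta(x,t)|\le Ct^{(1+\kappa)/2}.
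\end{equation}
In case (a) one can take $\kappa=\frac12$.
\end{theorem}
The rarefaction may be arbitrarily strong. The first bound implies that $u$ is close in $H^1\times L^2$ to the predicted kink train on all but a vanishing fraction of the unit intervals in the light cone.

\subsection{The corrected current}
Let $F$ be the union of the fans, and put $\vartheta=\chi-\eta$. In $F$ we have $\vartheta=\pm\eta_s$ and
\[
D_0\tau=\cosh\vartheta,\quad D_1\tau=\sinh\vartheta,\quad p=\frac{\sinh\vartheta}{\Lambda\tau},\quad q=\frac{\cosh\vartheta}{\Lambda\tau}.
\]
Define
\begin{equation}\label{fe}
\fe:=\bj\cdot\nabla\tau=\tfrac14\big(e^{-\vartheta}v_+^2+e^{\vartheta}v_-^2\big)\ge\tfrac12|v_+v_-| .
\end{equation}
This quantity is comparable to $|v|^2$. By \eqref{W} and \eqref{Pb}, identity \eqref{divj} reads
\[
\dv\bj=-\frac{\fe}{\Lambda\tau}+pP'v_0-q(b'g-bg')v_1\quad\text{in }F,
\]
and $\dv\bj=0$ outside $F$. The terms linear in $v$ are too large to be estimated directly. However, \eqref{veq} gives
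\begin{align*}
\dv(P\be_0)&=P'v_0+O(1/t),\\
\dv\big(b(v_0\be_0-v_1\be_1)\big)&=b'v_+v_--(b'g-bg')v_1+O\big((1+|v|)/t\big).
\end{align*}

Let $\Sigma$ be the part of $F$ within $x$-distance $2t^{1/4}$ of its edges. Choose a cutoff $0\le\zeta\le1$ with $|\nabla\zeta|\lesssim t^{-1/4}$. We require that $\zeta=1$ on $F\setminus\Sigma$, and that $\zeta=0$ outside $F$ and within distance $t^{1/4}$ of the edges. The current
\[
\hat\bj=\bj-\zeta\big(pP\be_0+qb(v_0\be_0-v_1\be_1)\big)
\]
is divergence free outside $F$. In $F$ it satisfies
\begin{equation}\label{hatj}
\dv\hat\bj=-\frac{\fe}{\Lambda\tau}-\zeta q\,b'v_+v_-+O\big((1+|v|)(t^{-2}+t^{-1}\mathbf 1_\Sigma)\big).
\end{equation}

\subsection{A bilinear estimate for dense trains}
For a general potential, the pointwise bound on $b'v_+v_-$ given by \eqref{fe} is not good enough. We improve it on average, using the fact that $v_+$ and $v_-$ travel in different directions. The estimate holds for solutions of any size.

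\begin{lemma}\label{lem:cell}
There is $E_0$ with the following property. For $E\le E_0$ there are a square $Q$ with null sides and a function $\psi\in C_c^\infty(Q)$, both depending smoothly on $E$, with $\psi\ge0$ and $\int\psi=1$, such that every solution of \eqref{KG} satisfies
\[
\cosh\eta_s\Big|\int\psi\,b'v_+v_-\Big|\le\frac{21}{10}\int\psi\,\fe+\frac1{10|Q|}\int_Q\fe .
\]
Here $v$ is computed with the constants $(0,E)$, and $\fe$ is the quadratic form in \eqref{fe} with either sign in $\vartheta=\pm\eta_s$.
\end{lemma}
\begin{proof}
By time reversal we may take $\vartheta=-\eta_s$. Dilate space-time by $(2/\delta)^{1/2}$. Then $g=(1+\delta\tilde V)^{1/2}$, $g'=O(\delta)$, $b=O(\delta)$ and $b'=\delta\tilde V+O(\delta^2)$.

Choose null coordinates $x_\pm$ with $\partial_\pm=D_0\pm D_1$, and write $v_+=\delta a$ and $v_-=d$. By \eqref{vdef} and \eqref{veq},
\begin{equation}\label{null}
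\partial_+u=g+\delta a,\quad\partial_-u=-g+d,\quad\partial_-a=-\delta^{-1}g'd,\quad\partial_+d=\delta g'a .
\end{equation}
Take $Q=[-L,L]^2$ with $L\ge1$. Let $\psi$ be a multiple of $\psi_1(x_+/L)\psi_1(x_-/L)$, where $\psi_1$ is a fixed even bump function. Put $N^2=|Q|^{-1}\int_Q(a^2+d^2)$.

By \eqref{dense}, $\fe/\cosh\eta_s=(1+O(\delta))\delta^2(\frac12a^2+\frac18\sigma^2d^2)$. It therefore suffices to show the following: for any $\eps'>0$, if $L$ is large and $\delta$ is then small,
\begin{equation}\label{cellgoal}
\delta^{-2}\Big|\int\psi\,b'v_+v_-\Big|\le\int\psi\big(a^2+\tfrac14\sigma^2d^2\big)+\eps'N^2 .
\end{equation}

Equations \eqref{null} give $b'v_+v_-=\partial_-(bv_+)+gb'v_++bg'v_-$. After an integration by parts, the left side of \eqref{cellgoal} is at most $C_1N$, with $C_1$ independent of $L$ and $\delta$. This proves \eqref{cellgoal} when $N\ge C_1/\eps'$.

Suppose now that $N\le C_1/\eps'$. Since $|\tilde Vad|\le a^2+\frac14\tilde V^2d^2$, it is enough to show that $\int\psi\,\Theta'(u)d^2$ is a small multiple of $N^2$, where $\Theta=\cI(\tilde V^2)$. We have
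\[
\partial_+(\Theta d^2)=\Theta'(g+\delta a)d^2+2\delta\Theta g'ad .
\]
It follows that
\[
\Big|\int\psi\,\Theta'd^2\Big|\lesssim(L^{-1}+\delta)N^2+\delta L^{-2}\int_Q|a|d^2 .
\]
The last two equations in \eqref{null} give
\[
\frac1L\int\sup_{x_-}|a|\,dx_+\lesssim LN,\qquad\frac1L\int\sup_{x_+}d^2\,dx_-\lesssim(1+L^2\delta^4)N^2 .
\]
The cubic term is therefore $\lesssim\delta L(1+L^2\delta^4)N^3$. Since $N\le C_1/\eps'$, we obtain \eqref{cellgoal} by choosing $L$ large and then $\delta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{th:rare}}
In case (a), decrease $E_0$ so that $\Lambda\ge\frac52$ for $E\le E_0$, and put $\Gamma=\frac{11}5$ and $\kappa=\frac12$. In case (b), put $\Gamma=2\cosh\eta_s\max|b'|$ and choose $\kappa\in(\frac14,1)$ close to $1$. In both cases
\begin{equation}\label{gap}
\Gamma<1+\kappa\Lambda\quad\text{uniformly in }F .
\end{equation}

Choose $\sigma_0>0$ so that $\tau>\sigma_0t$ on $F$. Let $\varpi=\max(\tau,\sigma_0t)^{-\kappa}$, with $\tau=0$ outside the light cone. This weight is comparable to $t^{-\kappa}$. Since $\bj$ is a future causal vector, $\bj\cdot\nabla\varpi\le0$ everywhere. Hence $\dv(\varpi\hat\bj)\le0$ outside $F$. In $F$, with $f=\zeta\varpi q$, we obtain from \eqref{hatj}
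\begin{equation}\label{weighted}
\dv(\varpi\hat\bj)=-(1+\kappa\Lambda)\frac{\varpi\fe}{\Lambda\tau}-f\,b'v_+v_-+\varpi\,O\big((1+|v|)(t^{-2}+t^{-1}\mathbf1_\Sigma)\big).
\end{equation}

Let $\Omega=F\cap\{t_1<t<t_2\}$ and $H^*=\sup_{t_1\le t\le t_2}t^{-\kappa}H(t)$. This supremum is finite, by the energy identity for constant parameters outside the light cone. We claim that for large $t_1$,
\begin{equation}\label{claim}
\Big|\int_\Omega f\,b'v_+v_-\Big|\le\int_\Omega(\Gamma+Ct_1^{-1/4})\frac{\varpi\fe}{\Lambda\tau}+C+Ct_1^{-1}H^*,
\end{equation}
with $C$ independent of $t_1$ and $t_2$. In case (b) this is immediate from \eqref{fe}.

In case (a), for each $z\in F$ take the objects $\psi,Q$ that Lemma \ref{lem:cell} provides for $E(z)$. Boost them by $\chi(z)$ and translate them to $z$, and call the results $\psi_z,Q_z$. Their diameters are bounded by a constant $d_0$. Let $\Omega'=F\cap\{t_1+d_0<t<t_2-d_0\}$. If $z\in\Omega'$ and $f(z)\ne0$, then $Q_z\subset\Omega$.

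The parameters vary by $O(1/t)$ over a cell, and $\zeta$ varies by $O(t^{-1/4})$. Therefore
\[
f(z')=\int_{\Omega'}f(z)\psi_z(z')\,dz+O(t^{-\kappa-5/4})
\]
for all $z'\in\Omega$ outside two strips of width $2d_0$ at $t=t_1$ and $t=t_2$. The strips contribute $O(t_1^{-1}H^*)$ to \eqref{claim}.

On $Q_z$, freezing the parameters at $z$ changes $v$ by $O((1+|v|)/t)$. It therefore changes $b'v_+v_-$ and $\fe$ by $O(t^{-1/4}|v|^2+t^{-7/4})$. Equation \eqref{KG} is Lorentz invariant, so Lemma \ref{lem:cell} applies in each cell. Multiply its conclusion by $\zeta\varpi/(\Lambda\tau)$, evaluated at $z$, and integrate over $z\in\Omega'$. Both $\int\psi_z(z')\,dz$ and $\int|Q_z|^{-1}\mathbf 1_{Q_z}(z')\,dz$ are at most $1+O(1/t)$. This proves \eqref{claim}.

Now integrate \eqref{weighted} over $t_1<t<t_2$. By \eqref{gap} and \eqref{claim}, for large $t_1$ a negative multiple of $\int_\Omega\varpi|v|^2/t$ is left over. It absorbs the error terms that are linear in $v$. What remains is bounded by
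\[
C\int_{t_1}^\infty t^{-\kappa-3/4}dt+C+Ct_1^{-1}H^*,
\]
and the integral converges because $\kappa>\frac14$. The time component of $\hat\bj$ differs from that of $\bj$ by $O((1+|v|)t^{-1}\mathbf1_F)$. Hence
\[
H^*\le C\big(1+t_1^{-\kappa}H(t_1)\big)+Ct_1^{-1}H^* .
\]
Fixing $t_1$ large gives the first bound in \eqref{rare}.

For the second bound, put $\Psi=M_{-1}^{-1}\int_0^ug^{-1}\,du'$. Then $\Psi-u$ and $\partial_E\Psi$ are bounded, and
\[
D_i(\Psi-\theta)=\frac{v_i}{M_{-1}g}+O(t^{-1}\mathbf1_F),\qquad i=0,1 .
\]
So $\|\nabla(\Psi-\theta)\|\lesssim t^{\kappa/2}$. The oscillation of $\Psi-\theta$ over $|x|\le2t$ is then $O(t^{(1+\kappa)/2})$. Its mean over that interval has time derivative $O(t^{(\kappa-1)/2})$. These two facts prove the second bound. \qed

\subsection{Data that are not expansive}
The next result shows that the hypothesis of expansion cannot be removed. It needs no assumption on the density of the trains.

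\begin{theorem}[absence of Whitham shocks]\label{th:noshock}
Let $u$ connect two states. Let $(c,E)(x/t)$ be a measurable field with values in a compact subset of $\region$, equal to $(c_\pm,E_\pm)$ for $\pm x>t$. If $H(t)=o(t)$ as $t\to\infty$, then the states are expansive, and the field is the rarefaction wave almost everywhere.
\end{theorem}
\begin{proof}
We first show that the field solves \eqref{cons} weakly. Approximate it in $L^2_{\rm loc}$ by a field that is constant on finitely many sectors. For the new field, the limiting space-time mean of $|v|^2$ is as small as we please.

In each sector, $u_t$, $u_x$ and the components of the energy-momentum tensor have the form $f(u)+O(|v|+|v|^2)$, with $f$ periodic. Put $f_0=\av{f/g}/M_{-1}$ and $f_1=\cI((f-f_0)/g)$. Then
\[
f(u)=f_0+D_1[f_1(u)]-f_1'v_1 ,
\]
and $f_1$ is bounded. So the dilates of these densities converge in distributions to their averages over the kink train. The three exact conservation laws pass to the limit and give \eqref{cons}.

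Because the field is self-similar, the three fluxes across a ray are locally Lipschitz functions of $\eta$. In the rest frame of the ray they are
\[
\omega=\frac{\sinh\vartheta}{M_{-1}},\qquad m=\omega M_1\cosh\vartheta,\qquad\Pi=\omega^2M_1M_{-1}-E .
\]
Conservation of kinks reads $d\omega/d\eta=-\cosh\vartheta/M_{-1}<0$.

The map $(\vartheta,E)\mapsto(\omega,m,\Pi)$ is injective. This is clear on $\omega=0$. For fixed $\omega\ne0$ we have
\[
\partial_E\Pi=\omega^2\Delta-1,\qquad\partial_E(m/\omega)^2=2M_1M_{-1}\,\partial_E\Pi .
\]
Suppose that $\Pi(E_1)=\Pi(E_2)$ with $E_1<E_2$. By \eqref{Delta}, $\partial_E\Pi$ changes sign exactly once on $(E_1,E_2)$, from negative to positive, while $M_1M_{-1}$ increases. Hence $m^2(E_2)>m^2(E_1)$. This proves injectivity, and it follows that the field is continuous in $\eta$.

Call $\eta$ \emph{sonic} if $\omega^2\Delta=1$, that is, if $\vartheta=\pm\eta_s$. Off the sonic set, $(\omega,\Pi)$ are local coordinates. There the field is locally Lipschitz, and so by \eqref{RI} it is locally constant. On the sonic set, $E$ and $\vartheta$ are smooth functions of $\omega$, because $\Delta'>0$. Hence the field is Lipschitz in $\eta$.

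By \eqref{RI} and \eqref{Lambda}, at almost every sonic point with $\omega>0$ we have $r_\eta=0$ and $s_\eta=2/\Lambda$. At almost every sonic point with $\omega<0$ we have $s_\eta=0$ and $r_\eta=2/\Lambda$. Each of these two sonic sets is an interval, since the field would be constant on a gap. Since $\omega$ decreases, the first interval lies to the left of the second.

Finally, the field is constant for large $|\eta|$. Across the line $x=\pm t$, the fluxes $e^{\mp\chi}/M_{-1}$ and $e^{\mp2\chi}M_1/M_{-1}$ are continuous. So $M_1M_{-1}$ is continuous there, and hence so are $E$ and $\chi$. The field is therefore the rarefaction wave joining the two given states.
\end{proof}

\section{A related hyperbolic system}\label{sec:hod}
\subsection{The solution as independent variable}
For slow modulations we rescale \eqref{KG} to
\begin{equation}\label{KGe}
\eps^2(u_{tt}-u_{xx})+V'(u)=0 .
\end{equation}
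A solution with $u_x>0$ has \emph{local parameters} $\bw=(c,E)^\top$, defined at each point by
\begin{equation}\label{local}
c=-\frac{u_t}{u_x},\qquad E=V(u)+\tfrac12\eps^2(u_t^2-u_x^2).
\end{equation}
They are constant exactly for traveling waves. We label the kinks by $y=\eps u$ and write $x=\xi(y,t)$. Define
\[
G(\bw,\phi)=-\frac{g(\phi,E)}\gamma,\quad
\bA=\nabla^2G=\begin{pmatrix}\gamma^3g&-c\gamma/g\\-c\gamma/g&1/(\gamma g^3)\end{pmatrix},\quad
\bJ=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
where $\nabla$ now acts on $\bw$. Since $\det\bA=g^{-2}$, the matrix $\bA$ is positive definite on $\region$.

\begin{lemma}
For smooth $\bw(y,t)$ with values in a compact subset of $\region$, equation \eqref{KGe} is equivalent to
\begin{equation}\label{hyp}
\partial_t\big[\nabla G(\bw,y/\eps)\big]=\bJ\bw_y,\qquad\xi_t=c,\quad\xi_y=G_E(\bw,y/\eps).
\end{equation}
\end{lemma}
\begin{proof}
Definition \eqref{local} says that $\eps u_x=\gamma g$, so that $G_E=\xi_y$ and $G_c=-\eps u_t$. The equation $\partial_tG_E=c_y$ is the compatibility condition for $\xi$. At fixed $y$, the time derivative is $\partial_t+c\partial_x$. A direct calculation then gives
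\[
E_y-\partial_tG_c=\eps^{-1}V'(u)+\eps(u_{tt}-u_{xx}).\qedhere
\]
\end{proof}

System \eqref{hyp} has the form of nonlinear elasticity in a layered medium \cite{LY}. Following a standard device of geometric optics \cite{JMR}, we solve it by restricting to $\phi=y/\eps$ a solution of
\begin{equation}\label{prof}
\bA(\bw,\phi)\bw_t=\bJ\cD\bw,\qquad\cD=\partial_y+\eps^{-1}\partial_\phi,\qquad(y,\phi)\in\R\times\TT .
\end{equation}
This system is symmetric hyperbolic. A smooth solution therefore persists as long as it is bounded in $C^1$ and stays in a compact subset of $\region$ \cite{Ma}.

The averaged system is
\begin{equation}\label{avg}
\bar\bA(\bw)\bw_t=\bJ\bw_y .
\end{equation}
For a solution of \eqref{avg}, define $x=\xi_0(y,t)$ by $\partial_t\xi_0=c$ and $\partial_y\xi_0=M_{-1}/\gamma$. Then $D_0=\gamma\partial_t$ and $D_1=\gamma c\partial_t+M_{-1}^{-1}\partial_y$, and \eqref{avg} is exactly Whitham's system \eqref{W}. In the variables $(y,t)$, equations \eqref{RI} read
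\begin{equation}\label{RIy}
r_t+\lambda r_y=0,\quad s_t+\mu s_y=0,\qquad
\lambda=\frac{\Delta^{-1/2}}{\cosh(\chi+\eta_s)},\quad\mu=-\frac{\Delta^{-1/2}}{\cosh(\chi-\eta_s)} .
\end{equation}
We fix a smooth positive function $\mathfrak m(r,s)$ such that
\begin{equation}\label{weight}
(\mu-\lambda)\mathfrak m_r+\mu_r\mathfrak m=0 .
\end{equation}

\subsection{The dispersion coefficient}
Put $\hat\bA=\cI\bA$, and define
\[
\bK=\av{\bA\bJ\hat\bA},\qquad\bB=\av{\bA\,\cI(\bJ\bA\bJ\hat\bA)}-\av{\bA\,\cI(\bJ\hat\bA)}\bJ\bar\bA .
\]
\begin{lemma}\label{lem:disp}
\emph{(i)} The eigenvalues of $\bJ(\bar\bA+\nu\bK+\nu^2\bB)$ are
\[
-\lambda^{-1}+\nu^2\beta\lambda^{-4}+O(\nu^3)\quad\text{and}\quad-\mu^{-1}+\nu^2\beta_1\mu^{-4}+O(\nu^3),
\]
where $\beta_1$ is smooth and
\begin{equation}\label{beta}
\beta=\tfrac12\lambda^4\gamma^3\sqrt{M_{-3}/M_1}\,\av{g^{-3}\Xi^2}>0 .
\end{equation}
Here $\Xi$ is the periodic function with $\Xi'=g-M_1g^{-3}/M_{-3}$ and $\av{g^{-3}\Xi}=0$.

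\emph{(ii)} There is a smooth Jacobian matrix $\bC(\bw)$ on $\region$ with $\bar\bA\bC+\bK=\bJ\bC\bJ\bar\bA$.
\end{lemma}
\begin{proof}
(i) Consider the Floquet problem $\bz_\phi=\nu(\bJ\bA-n)\bz$ for a periodic $\bz$ and a number $n$, both formal series in $\nu$. It is equivalent to $n\bar\bz=\bJ\av{\bA\bz}$ together with $\tilde\bz=\nu\cI((\bJ\bA-n)\bz)$. Iterating the second equation twice gives
\[
n\bar\bz=\bJ(\bar\bA+\nu\bK+\nu^2\bB)\bar\bz+O(\nu^3).
\]
So it suffices to compute $n$.

The ratio $z$ of the second component of $\bz$ to the first solves $z_\phi=\nu(A_{11}-A_{22}z^2)$, and $n=\av{A_{12}+A_{22}z}$. Expand $z=z_0+\nu z_1+\nu^2z_2+\cdots$. Periodicity gives, in turn,
\[
z_0=\mp\gamma^2\sqrt{M_1/M_{-3}},\qquad z_1=\gamma^3\Xi,\qquad\av{A_{22}(2z_0z_2+z_1^2)}=0 .
\]
Thus $n=\bar A_{12}+z_0\bar A_{22}-\nu^2\av{A_{22}z_1^2}/(2z_0)+O(\nu^3)$. The upper sign gives $-1/\lambda$ and \eqref{beta}. The function $\Xi$ is not zero, because $g$ is not constant.

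(ii) The matrix $\bK$ is antisymmetric, with $K_{12}=\gamma^2\av{g\,\cI g^{-3}}$. Take $\bC=\bJ\nabla^2(f(E)/\gamma)$. Then $\bar\bA\bC-\bJ\bC\bJ\bar\bA$ is antisymmetric, and its $(1,2)$ entry is $\gamma^2(M_1f''+M_{-3}f)$. So it suffices to solve the linear ordinary differential equation $M_1f''+M_{-3}f=-\av{g\,\cI g^{-3}}$.
\end{proof}
Part (ii) is an explicit instance of the removal of first-order terms in \cite{DGKM}.

\section{The Painlev\'e solution}\label{sec:painleve}
Let $U^0(X,T)$ be the real root of $X=TU^0-\frac16(U^0)^3$, wherever this root is unique and simple. For $T<0$ we have $-1/|T|\le U^0_X<0$. Fix a smooth function $B(X,T)$ that equals $U^0$ for $T\le-1$, and also for $|X|\ge C(1+|T|)^{3/2}$.

\begin{proposition}\label{prop:U}
There is a unique smooth real solution on $\R^2$ of
\begin{equation}\label{KdV}
\mathrm{KdV}[U]:=U_T+UU_X+\tfrac1{12}U_{XXX}=0
\end{equation}
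such that $U-B$ is bounded in every $H^j(\R)$, locally uniformly in $T$, and
\begin{equation}\label{Udecay}
\|\partial_X^j(U-U^0)\|\le C_j|T|^{-9/4-3j/2}\qquad(T\le-1,\ j\ge0).
\end{equation}
It also solves the second member of the Painlev\'e-I hierarchy,
\begin{equation}\label{PI2}
\mathcal P[U]:=X-TU+\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}=0 .
\end{equation}
\end{proposition}
A real pole-free solution of \eqref{PI2} was constructed by Claeys and Vanlessen \cite{CV} with Riemann-Hilbert methods; see \cite{GKK} for Kapaev's uniqueness theorem. We give a direct construction because we need the bounds \eqref{Udecay}.

\begin{proof}
For $U=B+Z$, equation \eqref{KdV} becomes
\begin{equation}\label{Zeq}
Z_T+ZZ_X+\tfrac1{12}Z_{XXX}+(BZ)_X=-\mathrm{KdV}[B].
\end{equation}
The right side lies in $H^\infty$ and is $O(|X|^{-8/3})$. All $X$-derivatives of $B$ are bounded, and only these derivatives enter the energy estimates. After truncating $B$, the energy method \cite{BS} therefore gives a local $H^\infty$ solution $Z_n$ with $Z_n(\cdot,-n)=0$. It persists as long as it is bounded in $H^2$.

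Let $I_0,I_1,I_2$ be the KdV invariants with densities
\[
Z^2,\qquad Z_X^2-4Z^3,\qquad Z_{XX}^2-20ZZ_X^2+20Z^4 .
\]
They are translation invariant, so after integration by parts $dI_j/dT$ involves only derivatives of $B$. Hence $|dI_j/dT|\le C(1+\|Z\|_{H^j}^2)$, where $C$ depends on the lower norms. This bounds the $L^2$, $H^1$ and $H^2$ norms in succession, so $Z_n$ is global.

For $T\le-1$, write $\mathsf z_j=\|\partial_X^jZ_n\|$. The scaling of $U^0$ gives
\[
\mathsf z_j'\le\Big(\frac{j+\frac12}{|T|}+C_j\|\partial_XZ_n\|_\infty\Big)\mathsf z_j+C_j\sum_{i<j}|T|^{-1-\frac32(j-i)}\mathsf z_i+C_j|T|^{-\frac{13}4-\frac{3j}2}.
\]
Note that $\frac94+\frac{3j}2>j+\frac12$. As long as $\|\partial_XZ_n\|_\infty\le|T|^{-2}$, induction on $j$ therefore gives \eqref{Udecay} for $Z_n$. This in turn implies $\|\partial_XZ_n\|_\infty\lesssim|T|^{-9/2}$. The bootstrap closes up to a negative time that is independent of $n$, and after that time the global bounds apply. A subsequence converges to the required $U$.

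The $L^2$ norm of the difference of two such solutions grows at rate at most $\frac1{2|T|}+C|T|^{-9/2}$ for $T\le-1$. Together with \eqref{Udecay}, this proves uniqueness.

It remains to prove \eqref{PI2}. The nonlinear expression $\mathcal P[U]-X+TU$ is $\frac1{480}$ times the variational derivative of $I_2$. Consequently, on any solution of \eqref{KdV},
\[
\mathcal P_T+U\mathcal P_X+\tfrac1{12}\mathcal P_{XXX}=0 .
\]
We apply this to $U_n=B+Z_n$. The energy estimates for \eqref{Zeq}, with weight $(1+X^2)^{1/2}$ and then with weight $1+X^2$, show that $X\partial_X^jZ_n\in L^2$ for all $j$. Each step uses the previous one with one more derivative. Hence $\mathcal P_n=\mathcal P[U_n]$ lies in $H^\infty$, and
\[
\frac d{dT}\|\mathcal P_n\|^2=\int(\partial_XU_n)\mathcal P_n^2\,dX .
\]
For $T\le-1$ we have $\partial_XU_n\le\|\partial_XZ_n\|_\infty$, which is integrable in $T$. By scaling, $\|\mathcal P_n(\cdot,-n)\|\lesssim n^{-5/4}$. So $\mathcal P_n\to0$.
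\end{proof}

\section{Wave breaking}\label{sec:break}
\subsection{The gradient catastrophe}
Let $\bw_0(y,t)$ be a smooth solution of \eqref{avg} for $0\le t<t_*$ that is constant near $y=-\infty$ and near $y=+\infty$. Denote its Riemann invariants by $r_0,s_0$. Let $Y(\alpha,t)$ be the $\lambda$-characteristic with $Y(\alpha,0)=\alpha$. In the coordinates $(\alpha,t)$, system \eqref{RIy} reads
\begin{equation}\label{char}
Y_t=\lambda,\qquad r_t=0,\qquad Y_\alpha s_t+(\mu-\lambda)s_\alpha=0 .
\end{equation}
\begin{definition}[generic catastrophe]
The solution $\bw_0$ has a \emph{generic catastrophe} at $t_*$ if the following hold.
\begin{itemize}
\item[(i)] $(Y,r_0,s_0)$ extends a little beyond $t_*$ as a smooth solution of \eqref{char}, with values in a compact subset of $\region$.
\item[(ii)] $Y_\alpha>0$ for $t\le t_*$, except at one point $(\alpha_*,t_*)$. At that point $Y_\alpha=Y_{\alpha\alpha}=0$, $Y_{\alpha\alpha\alpha}>0$ and $Y_{\alpha t}<0$.
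\end{itemize}
\end{definition}
This is the usual cusp catastrophe \cite{DGKM}. By \eqref{Lambda} it occurs for every $V$. For example, take $s_0$ constant, and let $\partial_y\lambda(\bw_0(y,0))$ have a unique, non-degenerate, negative global minimum. A catastrophe of the other family is reduced to this one by $(x,u)\mapsto(-x,-u)$.

A star denotes a value at the catastrophe. By \eqref{char}, $s_\alpha=0$ there, so $Y_{\alpha t}=\lambda_r\partial_\alpha r_0$ and $\lambda_r^*\neq0$. Put
\begin{equation}\label{scales}
\begin{gathered}
k=-\Big(\frac{Y_{\alpha\alpha\alpha}}{Y_{\alpha t}^3}\Big)_*>0,\qquad h=\Big(\frac{12\beta_*\eps^2}{k^2}\Big)^{1/7},\\
T=\frac{t-t_*}{kh^2},\qquad X=\frac{y-y_*-\lambda_*(t-t_*)}{kh^3}.
\end{gathered}
\end{equation}
Expand $Y$ by Taylor's formula, with $\alpha-\alpha_*=O(h)$. This gives
\begin{equation}\label{cubic}
h^{-1}\lambda_r^*(r_0-r_*)\to U^0(X,T)\quad\text{in }C^\infty_{\rm loc},
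\end{equation}
both for $T<0$ and, on bounded intervals of $T$, for large $|X|$.

Let $\ell=(t_*-t)^{1/2}$, and let $\partial^j$ denote any derivative of order $j$ in $(y,t)$. We write $f\in\cS^m$ if, for all $i$ and $j$,
\[
\sup_\phi\|\partial^j\partial_\phi^if\|_{L^2(\R)}\lesssim\ell^{\,m+3/2-3j}\qquad(0\le t<t_*).
\]
Then $|\partial^jf|\lesssim\ell^{\,m-3j}$. It follows that $\cS^m\cS^{m'}\subset\cS^{m+m'}$ and $\partial\cS^m\subset\cS^{m-3}$.

\begin{lemma}\label{lem:w0}
Let $d=\ell+\min(|\alpha-\alpha_*|,1)$. Then $Y_\alpha$ is comparable to $d^2$, and for $j\ge1$
\begin{equation}\label{dbounds}
|\partial^j\bw_0|\lesssim d^{\,1-3j},\qquad|\partial^js_0|\lesssim d^{\,3-3j}.
\end{equation}
Moreover $\partial\bw_0\in\cS^{-2}$. With $h$ in place of $\ell$, the bounds \eqref{dbounds} also hold when $T$ is bounded and $|X|$ is large.
\end{lemma}
\begin{proof}
The claim about $Y_\alpha$ follows from Taylor's formula. Say that $f(\alpha,t)$ has order $m$ if $|\partial_\alpha^i\partial_t^jf|\lesssim d^{\,m-i-2j}$ for all $i,j$. Smooth functions have order $0$, and $1/Y_\alpha$ has order $-2$. The derivatives $\partial_y=Y_\alpha^{-1}\partial_\alpha$ and $\partial_t|_y=\partial_t-\lambda\partial_y$ lower the order by $3$.

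So $\partial\bw_0$ has order $-2$. By \eqref{char}, $\partial s_0$ is smooth in $(\alpha,t)$, so it has order $0$. Finally, $\int d^{2m}Y_\alpha\,d\alpha\lesssim\ell^{2m+3}$ on a bounded interval whenever $m<-\frac32$.
\end{proof}
In particular, multiplication by a smooth function of $(\bw_0,\phi)$ preserves each class $\cS^m$.

\subsection{The outer expansion}
Expansions with weights of this kind were used for viscous shock formation in \cite{Il,ChG,ACG}. In this subsection all coefficients are evaluated at $\bw_0$. The linearization of \eqref{avg} is $\cL\bz=\partial_t(\bar\bA\bz)-\bJ\bz_y$.

\begin{lemma}\label{lem:lin}
Let $m<-\frac52$. If $\cL\bz\in\cS^{m-2}$ and $\bz(\cdot,0)\in C_c^\infty$, then $\bz\in\cS^m$.
\end{lemma}
\begin{proof}
Let $(a,b)$ be the variation of $(r,s)$ that corresponds to $\bz$. Then
\begin{align*}
a_t+\lambda a_y+(\lambda_ra+\lambda_sb)\partial_yr_0&\in\cS^{m-2},\\
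b_t+\mu b_y+(\mu_ra+\mu_sb)\partial_ys_0&\in\cS^{m-2}.
\end{align*}
Put $a_j=\partial_y^ja$, $b_j=\partial_y^jb$ and $n_j=m+\frac32-3j$. Suppose that the required bounds hold for fewer than $j$ derivatives. Since $\partial_ys_0$ is bounded, Lemma \ref{lem:w0} gives
\begin{align*}
\|(\partial_t+\lambda\partial_y+(j+1)\lambda_y)a_j\|&\lesssim\ell^{\,n_j-2}+\|a_j\|+\ell^{-2}\|b_j\|,\\
\|(\partial_t+\mu\partial_y+j\mu_y)b_j\|&\lesssim\ell^{\,n_j-2}+\|a_j\|+\|b_j\| .
\end{align*}

Consider the propagators of these two operators from time $t'$ to a later time $t$. The first operator conserves $Y_\alpha^{j+1}a_j$ along characteristics. Its propagator therefore has $L^2$ norm at most
\[
\sup_\alpha\Big(\frac{Y_\alpha(t')}{Y_\alpha(t)}\Big)^{j+1/2}\lesssim(\ell'/\ell)^{2j+1}.
\]
Along a $\mu$-characteristic, \eqref{weight} gives $\mu_y=-\frac d{dt}\log\mathfrak m+O(1)$. So the second propagator is uniformly bounded.

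Let $N(t)=\ell^{-n_j}(\|a_j\|+\|b_j\|)$ and $N^*(t)=1+\int_0^tN$. Duhamel's formula gives $\|b_j\|\lesssim\ell^{\,n_j}N^*$. Since $n_j+2j+1<0$, it then gives $\|a_j\|\lesssim\ell^{\,n_j}N^*$. Gronwall's inequality shows that $N$ is bounded. Time derivatives are recovered from the equation.
\end{proof}

We look for a formal solution $\sum\eps^n\bw_n(y,t,\phi)$ of \eqref{prof}. The coefficient of $\eps^n$ in $\nabla G$ is $\bA\bw_n+\bq_n$. Here $\bq_n$ is a sum of products of at least two of $\bw_1,\dots,\bw_{n-1}$, whose indices add up to $n$. The equations to be solved are $\tilde\bw_1=\bJ\hat\bA\partial_t\bw_0$ and, for $n\ge1$,
\begin{equation}\label{hier}
\cL\bar\bw_n=-\partial_t\av{\bA\tilde\bw_n+\bq_n},\qquad
\tilde\bw_{n+1}=\cI\big(\bJ\partial_t(\bA\bw_n+\bq_n)-\partial_y\bw_n\big).
\end{equation}
Since $\bC$ is a Jacobian, Lemma \ref{lem:disp}(ii) shows that $\bar\bw_1=\bC\partial_t\bw_0$ solves the first of these for $n=1$. We make this choice, so that $\bw_1\in\cS^{-2}$. For $n\ge2$ we write
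\[
\bar\bw_n=\bz_n+\partial_t(\bC\bz_{n-1}),\qquad\bz_1=0,
\]
and we prescribe arbitrary initial values $\bz_n(\cdot,0)\in C_c^\infty$.

\begin{lemma}\label{lem:outer}
Let $m_n=1-\frac72n$. For all $n\ge1$,
\begin{equation}\label{ind}
\bz_n\in\cS^{m_n},\qquad\cL\bz_n\in\cS^{m_n-2},\qquad\bw_n-\bz_n\in\cS^{m_n+1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The claim holds for $n=1$. Suppose that it holds up to $n-1$, and write $\bz=\bz_{n-1}$. Then $\bq_n\in\cS^{m_n+1}$, and \eqref{hier} gives
\begin{equation}\label{tildew}
\tilde\bw_n-\bJ\hat\bA\bz_t\in\cS^{m_n+1}.
\end{equation}
Modulo $\cS^{m_n-2}$, the first equation in \eqref{hier} is therefore
\[
\cL\bz_n=-\partial_t\big[\bar\bA\partial_t(\bC\bz)-\bJ\partial_y(\bC\bz)+\bK\bz_t\big].
\]
By Lemma \ref{lem:disp}(ii), the bracket equals $\bJ\bC\bJ\,\cL\bz$ plus terms in $\cS^{-2}\cS^{m_{n-1}}$. So the bracket lies in $\cS^{m_{n-1}-2}$. Its derivative lies in $\cS^{m_{n-1}-5}\subset\cS^{m_n-2}$.

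Since $m_n\le-6$, Lemma \ref{lem:lin} gives $\bz_n\in\cS^{m_n}$. The last claim in \eqref{ind} follows from \eqref{tildew}.
\end{proof}

\subsection{Universality at the catastrophe}
\begin{definition}[prepared data]
A family of smooth data for \eqref{prof} is \emph{prepared to order $N$} if it differs from $\sum_{n\le N}\eps^n\bw_n(\cdot,0,\cdot)$ by a function in $H^\infty(\R\times\TT)$ whose $H^{30}$ norm is $O(\eps^{N+1})$. The corresponding solution $u^\eps$ of \eqref{KGe} is obtained from \eqref{hyp}, with $\xi(0,0)=\xi_0(0,0)$.
\end{definition}

Let $x_*=\xi_0(y_*,t_*)$, and let $V_*=\tanh(\chi+\eta_s)_*=c_*+\lambda_*(M_{-1}/\gamma)_*$ be the characteristic velocity there. Put
\[
\mathsf X=\Big(\frac{\gamma}{M_{-1}}\Big)_*\frac{x-x_*-V_*(t-t_*)}{kh^3}.
\]

\begin{theorem}[universal profile at breaking]\label{th:break}
Let $V$ satisfy Assumption \ref{as:V}, and let $\bw_0$ have a generic catastrophe. There is an integer $N$ such that the following holds for data prepared to order $N$.

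For every $T_+$ and all small $\eps$, the solution satisfies $u^\eps_x>0$ up to the time $t_*+kh^2T_+$. The Riemann invariants $r^\eps,s^\eps$ of its local parameters \eqref{local} satisfy
\begin{equation}\label{univ}
r^\eps(x,t)=r_*+\frac h{\lambda_r^*}U(\mathsf X,T)+o(h),\qquad s^\eps(x,t)=s_*+o(h)
\end{equation}
as $\eps\to0$, uniformly for $(\mathsf X,T)$ in compact sets. Here $U$ is the solution of Proposition \ref{prop:U}, and $h$ is given by \eqref{scales} and \eqref{beta}.
\end{theorem}
The breaking region thus has duration $\eps^{4/7}$ and width $\eps^{6/7}$, and it contains about $\eps^{-1/7}$ kinks. The potential enters only through the constants. Formula \eqref{univ} holds on both sides of the breaking time.

We prove the theorem in the next two subsections. Norms are now taken over $\R\times\TT$. We use the elementary inequality
\begin{equation}\label{sob}
\|f\|_\infty^2\lesssim(\|f\|+\|f_\phi\|)(\|f_y\|+\|f_{y\phi}\|).
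\end{equation}

\subsection{The approach to the catastrophe}
Put $\varkappa=\eps\ell^{-7/2}$. This is a constant multiple of $|T|^{-7/4}$.

\begin{proposition}\label{prop:outer}
For $N$ large there is $\varkappa_0>0$ such that the solution of \eqref{prof} exists as long as $\varkappa\le\varkappa_0$. On that interval, $\bd'=\bw-\bw_0-\eps\bw_1$ satisfies
\[
\|\partial^j\bd'\|\lesssim\varkappa^2\ell^{\,5/2-3j}\quad(j\le20),\qquad|\partial^j\bd'|\lesssim\varkappa^2\ell^{\,1-3j}\quad(j\le18).
\]
\end{proposition}
\begin{proof}
Run the recursion \eqref{hier} up to $n=N+2$, but set $\bz_{N+1}=\bz_{N+2}=0$ instead of solving for these two terms. Put $\bw^a=\sum_{n\le N+2}\eps^n\bw_n$, and let $\bff=\bA(\bw^a,\phi)\bw^a_t-\bJ\cD\bw^a$ be its residual.

The terms of $\bff$ up to order $\eps^N$ vanish. The term of order $\eps^{N+1}$ is the unsolved mean equation. By the proof of Lemma \ref{lem:outer}, it lies in $\cS^{m_{N+1}-2}$. By \eqref{tildew}, $\bw_{N+2}\in\cS^{m_{N+2}+1}$, so the term of order $\eps^{N+2}$ lies in $\cS^{m_{N+2}-2}$. The Taylor remainder is the time derivative of products of at least two of the correctors, and it obeys the corresponding bound. Hence
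\[
\|\partial^j\bff\|\le C_N\varkappa^{N+1}\ell^{\,1/2-3j}.
\]
If $\varkappa_0=\varkappa_0(N)$ is small, then also $|\partial^j\bw^a|\le C\ell^{\,1-3j}$ for $1\le j\le21$, with $C$ independent of $N$.

The error $\bd=\bw-\bw^a$ solves
\begin{equation}\label{err}
\bA(\bw)\bd_t-\bJ\cD\bd=-\big(\bA(\bw)-\bA(\bw^a)\big)\bw^a_t-\bff .
\end{equation}
Assume, as a bootstrap hypothesis, that $|\partial^j\bd|\le\varkappa\ell^{\,1-3j}$ for $j\le10$. Apply $\partial^j$ to \eqref{err}, with $j\le20$. This derivative commutes with the skew operator $\bJ\cD$.

Apart from $\partial^j\bff$, every source term is a bounded function times a product of at least two factors. Each factor is a derivative of $\bw^a$ of positive order, or a derivative of $\bd$ of order at most $j$. The orders add up to $j+1$, and at least one factor involves $\bd$. At most one such factor has order above $10$. We estimate the highest derivative of $\bd$ in $L^2$ and the other factors in $L^\infty$. For
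\[
\mathcal E^2=\sum_{j\le20}\ell^{6j}\int\bA(\bw)\partial^j\bd\cdot\partial^j\bd
\]
this gives
\[
\mathcal E'\le C_0\ell^{-2}\mathcal E+C_N\varkappa^{N+1}\ell^{1/2},
\]
where $C_0$ is independent of $N$.

At $t=0$ each time derivative costs at most a factor $\eps^{-1}$, so $\mathcal E(0)\lesssim\eps^{N-19}$. If $N$ is large in terms of $C_0$, integration gives
\[
\mathcal E\lesssim\eps^{N-19}\ell^{-2C_0}+\varkappa^{N+1}\ell^{5/2}\lesssim\varkappa^3\ell^{5/2}.
\]
Solving \eqref{err} for $\bd_\phi$ shows that $\partial^j\bd_\phi$ obeys the same $L^2$ bound as $\partial^j\bd$ for $j\le19$, because $\eps\ell^{-3}\lesssim1$. By \eqref{sob}, $|\partial^j\bd|\lesssim\varkappa^3\ell^{\,1-3j}$ for $j\le18$. This closes the bootstrap when $\varkappa_0$ is small. The proposition now follows from Lemma \ref{lem:outer}.
\end{proof}

\subsection{Passage through the catastrophe}
Fix $T_0\ge1$ so large that $\varkappa\le\varkappa_0$ for $T\le-T_0$. Fix also a compact neighborhood $\mathcal K\subset\region$ of the range of $\bw_0$. Let $M$ be a large constant, to be chosen in Step 5. Let $T_\eps\le T_+$ be the largest time such that
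\begin{equation}\label{boot}
\bw\in\mathcal K,\qquad|\partial^j\bw|\le Mh^{1-3j}\quad(1\le j\le10)\qquad\text{on }[-T_0,T_\eps].
\end{equation}
We use two further parameters, $T_1>T_0$ and $R\gg(T_1+|T_+|)^{3/2}$, and we work on $[-T_1,T_\eps]$. The symbol $o(\cdot)$ refers to $\eps\to0$ with $M$, $T_1$ and $R$ fixed. Recall that $\eps$ is a constant multiple of $h^{7/2}$.

\smallskip\noindent\emph{Step 1: higher derivatives.}
Apply $\partial^j$ to \eqref{prof}, with $1\le j\le20$. The commutator is a sum of products of at least two derivatives of $\bw$, of total order $j+1$. As in Proposition \ref{prop:outer}, \eqref{boot} gives an energy inequality with growth rate $C_Mh^{-2}$, on a time interval of length $O(h^2)$. Hence
\[
\|\partial^j\bw\|\le C_Mh^{5/2-3j}\quad(1\le j\le20),\qquad|\partial^j\bw|\le C_Mh^{1-3j}\quad(1\le j\le18).
\]
The second bound uses \eqref{sob}, with $\bw_\phi$ expressed by \eqref{prof}.

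We write $f=\cO(h^m)$ if $\|\partial^jf\|\lesssim h^{m+3/2-3j}$ and $|\partial^jf|\lesssim h^{m-3j}$. Thus $\partial\bw=\cO(h^{-2})$ for $j\le17$. The calculation in Step 2 uses up at most eight of these derivatives.

\smallskip\noindent\emph{Step 2: reduced equations.}
Equation \eqref{prof} splits into
\[
\tilde\bw=\eps\,\cI(\bJ\bA(\bw)\bw_t-\bw_y),\qquad\bar\bw_y=\bJ\partial_t\av{\nabla G(\bw,\phi)}.
\]
The first equation gives $\tilde\bw=\cO(h^{3/2})$. From now on we evaluate coefficients at $\bar\bw$. The second equation then gives
\begin{equation}\label{lead}
\bar\bw_y=\bJ\bar\bA\bar\bw_t+\cO(h^{-3/2}).
\end{equation}
Iterating the first equation twice, we obtain
\[
\tilde\bw=\eps\bJ\hat\bA\bar\bw_t+\eps^2\big(\cI(\bJ\bA\bJ\hat\bA)\bar\bw_{tt}-\cI(\bJ\hat\bA)\bar\bw_{ty}\big)+\cO(h^{5/2}).
\]
Also $\av{\nabla G(\bw,\phi)}=\nabla\bar G(\bar\bw)+\av{\bA\tilde\bw}+\cO(h^3)$. Using \eqref{lead} to eliminate $\bar\bw_{ty}$, we find
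\begin{equation}\label{mean}
\bar\bw_y=\bJ(\bar\bA\bar\bw_t+\eps\bK\bar\bw_{tt}+\eps^2\bB\bar\bw_{ttt})+\cO(h^{-1/2}).
\end{equation}

Let $\bP_0$ be the Jacobian matrix of $(r,s)$, which diagonalizes $\bJ\bar\bA$. The eigenvalues are simple. So there are smooth matrices $\bP_1,\bP_2$ such that $\bP_0+\nu\bP_1+\nu^2\bP_2$ diagonalizes $\bJ(\bar\bA+\nu\bK+\nu^2\bB)$ up to $O(\nu^3)$. Define
\[
(\hat r,\hat s)^\top=(r,s)^\top(\bar\bw)+\eps\bP_1\bar\bw_t+\eps^2\bP_2\bar\bw_{tt}=(r,s)^\top(\bar\bw)+\cO(h^{3/2}).
\]
Both $\eps(\partial\bw)^2$ and $\eps^3\partial^4\bw$ are $\cO(h^{-1/2})$. Modulo $\cO(h^{-1/2})$, we may therefore treat $\eps\partial_t$ as the scalar $\nu$ in \eqref{mean}. Lemma \ref{lem:disp}(i) gives
\[
\hat r_y=-\lambda^{-1}\hat r_t+\eps^2\beta\lambda^{-4}\hat r_{ttt}+\cO(h^{-1/2}).
\]
In particular $\hat r_t+\lambda\hat r_y=\cO(h^{-1})$, so $\eps^2\hat r_{ttt}=-\eps^2\lambda^3\hat r_{yyy}+\cO(1)$. The same argument applies to $\hat s$. We arrive at
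\begin{equation}\label{red}
\hat r_t+\lambda\hat r_y+\eps^2\beta\hat r_{yyy}=\cO(h^{-1/2}),\qquad
\hat s_t+\mu\hat s_y+\eps^2\beta_1\hat s_{yyy}=\cO(h^{-1/2}).
\end{equation}
Here the coefficients may be evaluated at $(\hat r,\hat s)$. The right sides have $L^2$ norm $O(h)=o(h^{1/2})$.

\smallskip\noindent\emph{Step 3: comparison functions.}
Let $\zeta$ now be a smooth cutoff that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\zeta_R=\zeta(X/R)$ and $L=h^{7/4}$, and define
\[
r^c=\zeta_R\Big(r_*+\frac{hU}{\lambda_r^*}\Big)+(1-\zeta_R)r_0,\qquad
s^c=s_0+\zeta\Big(\frac{y-y_*}L\Big)(s_*-s_0).
\]
These formulas use $\bw_0$ only where it is smooth. We have $s^c-s_0=O(L)$, on a set of length $O(L)$. Also $s^c_y$ is bounded, and $s^c=s_*$ for $|X|\le2R$.

Substitute $(r^c,s^c)$ into the left sides of \eqref{red}. By \eqref{dbounds}, the residual of the second equation has norm $O(L^{1/2})=o(h^{1/2})$.

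For the first equation, consider first the region $|X|\le2R$. By \eqref{cubic},
\[
h^{-1}\lambda_r^*(r^c-r_*)\to U^R:=\zeta_RU+(1-\zeta_R)U^0 .
\]
By the choice of $h$, the residual there is $(\lambda_r^*kh)^{-1}(\mathrm{KdV}[U^R]+o(1))$. In the region $|X|\ge2R$, the residual consists of $\eps^2\beta\partial_y^3r_0$ and a term $O(L)\partial_yr_0$. Their norms are $O(h^{1/2}R^{-13/6})+o(h^{1/2})$.

The residual of the first equation thus has norm at most $h^{1/2}(\varrho_R(T)+o(1))$, where $\varrho_R$ is a constant times $\|\mathrm{KdV}[U^R]\|+R^{-13/6}$. Now $\mathrm{KdV}[U^R]$ is supported in $|X|\ge R$. With $Z=U-U^0$, it equals
\[
\tfrac1{12}(1-\zeta_R)U^0_{XXX}+(\zeta_R^2-\zeta_R)ZZ_X
\]
plus terms in which $\zeta_R$ is differentiated. The largest of those is $U^0Z\,\partial_X\zeta_R=O(R^{-2/3})Z$. By Proposition \ref{prop:U} and dominated convergence, $\int_{-T_1}^{T_+}\varrho_R\,dT\to0$ as $R\to\infty$.

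\smallskip\noindent\emph{Step 4: the $L^2$ estimate.}
Put $a=\hat r-r^c$ and $b=\hat s-s^c$, and define
\[
\mathsf a=h^{-5/2}\|a\|,\qquad\mathsf b=h^{-5/2}\|\mathfrak m(\hat r,\hat s)^{1/2}b\| .
\]
At $T=-T_1$, we apply Proposition \ref{prop:outer}, \eqref{Udecay} and \eqref{cubic}. Since $\eps\|\bw_1\|$ and $L^{3/2}$ are both $o(h^{5/2})$, we get
\[
\mathsf a+\mathsf b\le CT_1^{-9/4}+o(1)\qquad(T=-T_1).
\]

Subtract the equations for $(r^c,s^c)$ from \eqref{red}. Multiply the two differences by $a$ and $\mathfrak mb$, and integrate. The dispersive terms are negligible. Indeed,
\[
\eps^2\int\beta aa_{yyy}=\eps^2\int\big(\tfrac32\beta_ya_y^2-\tfrac12\beta_{yyy}a^2\big)=O(h^4)+O(h^{-1})\|a\|^2,
\]
whereas the relevant scales are $h^3$ and $h^{-2}\|a\|^2$. Differences of dispersion coefficients contribute $O(h^{-1})(\|a\|^2+\|b\|^2)$. The same estimates hold for $b$.

The remaining quadratic terms in $\frac d{dt}\int a^2$ and $\frac d{dt}\int\mathfrak mb^2$ are, respectively,
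\[
\int\lambda_ya^2-2\int(\lambda_ra+\lambda_sb)r^c_ya
\quad\text{and}\quad
\int\big(\mathfrak m_t+(\mu\mathfrak m)_y\big)b^2+O(\|a\|^2+\|b\|^2).
\]
In the first expression, $\lambda_r$ and $\lambda_s$ are evaluated at intermediate points. In the second, \eqref{weight} and \eqref{red} give $\mathfrak m_t+(\mu\mathfrak m)_y=\mathfrak m\mu_s\hat s_y+O(h^{-1})$.

For $T\le-T_0$ we use Proposition \ref{prop:outer}, \eqref{Udecay}, \eqref{dbounds}, \eqref{cubic} and the bound $|U^0_X|\le1/|T|$. They give, with $C$ independent of $T_1$ and $R$,
\begin{align*}
h^2|\hat s_y|&\le C|T|^{-9/2}+o(1),\\
kh^2\max(|\lambda_r\hat r_y|,|\lambda_rr_y^c|)&\le|T|^{-1}+C|T|^{-9/2}+o(1).
\end{align*}
Therefore, up to terms $o(1)(1+\mathsf a^2+\mathsf b^2)$,
\begin{equation}\label{ab}
\begin{split}
\frac{d\mathsf b^2}{dT}&\le C|T|^{-9/2}\mathsf b^2,\\
\frac{d\mathsf a^2}{dT}&\le\Big(\frac3{|T|}+C|T|^{-9/2}\Big)\mathsf a^2+C\Big(\frac{\mathsf b}{|T|}+\varrho_R\Big)\mathsf a .
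\end{split}
\end{equation}
The first inequality gives $\mathsf b\le CT_1^{-9/4}+o(1)$. In the second, the amplification factor for $\mathsf a$ is at most $CT_1^{3/2}$, and $\frac32<\frac94$.

On $[-T_0,T_\eps]$, inequalities of the form \eqref{ab} hold with coefficients bounded by a constant $C_M$ that is independent of $T_1$ and $R$. We conclude that
\begin{equation}\label{small}
\sup_{[-T_0,T_\eps]}(\mathsf a+\mathsf b)\le C_M\Big(T_1^{-3/4}+T_1^{3/2}\int_{-T_1}^{T_+}\varrho_R\,dT\Big)+o(1).
\end{equation}
The right side can be made as small as we please by choosing $T_1$ large, then $R$ large, and then $\eps$ small.

\smallskip\noindent\emph{Step 5: closing the bootstrap.}
On $[-T_0,T_+]$ and for small $\eps$, the $y$-derivatives of $r^c$ and $s^c$ satisfy bounds of the form in Step 1. The constants are independent of $M$, $T_1$ and $R$. Interpolate between \eqref{small} and Step 1. This shows that $h^{3j-1}(|\partial_y^ja|+|\partial_y^jb|)$ is as small as we please for $j\le10$.

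Time derivatives of $\bar\bw$ are given by \eqref{lead}, and $\tilde\bw=\cO(h^{3/2})$. It follows that $|\partial^j\bw|\le M_0h^{1-3j}$ for $1\le j\le10$, with $M_0$ independent of $M$. It also follows that $\bw$ stays in the interior of $\mathcal K$.

Choose $M$ larger than $M_0$, and large enough that \eqref{boot} holds strictly at $T=-T_0$. Then $T_\eps=T_+$ for small $\eps$. The case $j=0$ of the interpolation gives \eqref{univ} with $X$ in place of $\mathsf X$. Since $T_0$ may be taken arbitrarily large, this holds on every compact set.

\smallskip\noindent\emph{Step 6: return to the variable $x$.}
It remains to show that $\mathsf X=X+o(1)$ on compact sets. Put $\bar\xi(y,t)=\xi_0(y,0)+\int_0^t\bar c\,dt'$. At $t=0$ we have $\xi-\xi_0=O(\eps)$ for bounded $y$. Also $\tilde\bw=O(\eps\ell^{-2})$ for $T\le-T_0$, and $\tilde\bw=O(h^{3/2})$ afterwards. Hence
\[
\xi-\bar\xi=O(\eps|\log\eps|)=o(h^3).
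\]
By Proposition \ref{prop:outer}, at $T=-T_1$ we have
\[
\bar\xi-\xi_0=O(\eps|\log\eps|+\eps^2\ell^{-4})=o(h^3)+O(h^3T_1^{-2}).
\]

The mean of the equation $\partial_tG_E=c_y$ gives $\bar\xi_y=\av{G_E(\bw,\phi)}+O(\eps)$. Therefore
\[
(\partial_t+\lambda_*\partial_y)\bar\xi=\bar c+\lambda_*\bar G_E(\bar\bw)+o(h).
\]
The function $c+\lambda_*\bar G_E$ equals $V_*$ at the catastrophe. Its $r$-derivative vanishes there, because $(\bJ+\lambda\bar\bA)\partial_r\bw=0$. By Step 5, the right side is thus $V_*+o(h)$ for bounded $X$ and $T$.

The same calculation for $\xi_0$, integrated backward from the catastrophe, gives
\[
\xi_0-x_*-V_*(t-t_*)=(M_{-1}/\gamma)_*kh^3X+o(h^3)\qquad\text{at }T=-T_1 .
\]
Integrating forward along the lines of constant $X$, we obtain $|\mathsf X-X|\le CT_1^{-2}+o(1)$. Now let $T_1\to\infty$. Since $\xi$ is increasing in $y$, compact sets of $\mathsf X$ correspond to compact sets of $X$. This completes the proof of Theorem \ref{th:break}. \qed

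\section{Summary of results}\label{sec:summary}
\begin{theorem}[kink trains at the singularities of modulation theory]
Let $V$ be any smooth, non-constant periodic potential.
\begin{itemize}
\item[(i)] Every solution that connects two expansive kink trains with $E_m\le E_0(V)$ follows Whitham's rarefaction wave for all time. Its relative energy is $O(t^{1/2})$, and its phase error is $O(t^{3/4})$.
\item[(ii)] If the two trains are not expansive, there is no self-similar modulated kink train, with parameters in a compact subset of $\region$, whose relative energy is $o(t)$.
\item[(iii)] At a generic gradient catastrophe, for kink trains of any density and for prepared data, the local parameters of the exact solution are given by \eqref{univ}. The profile $U$ solves \eqref{KdV} and \eqref{PI2}, and it is independent of $V$ and of the data.
\end{itemize}
\end{theorem}
\begin{proof}
Statement (i) is case (a) of Theorem \ref{th:rare}, and (ii) is Theorem \ref{th:noshock}. Statement (iii) is Theorem \ref{th:break} together with Proposition \ref{prop:U}.
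\end{proof}

\section{Extensions}\label{sec:ext}
Several natural extensions are not proved here.

\subsection{Dilute trains}
For trains that are not dense, Theorem \ref{th:rare} requires the explicit inequality (b), which we do not claim in general. The proof would apply at any density for which Lemma \ref{lem:cell} holds with two constants whose sum is less than $1+\Lambda$. Expansion into a vacuum is not covered.

\subsection{Unprepared data and later times}
Theorem \ref{th:break} requires prepared data, and it gives no rate for the error $o(h)$. It follows the solution for a time of order $\eps^{4/7}$ beyond the catastrophe. The behavior at a fixed later time remains open. So does the behavior of Riemann data in compression, for which Theorem \ref{th:noshock} shows that a self-similar single-phase description is impossible.

\end{document}
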